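# Only finitely many graphs have a given defect or excess

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a large graph of degree at least 3, and of diameter at least 3 or girth at least 7, either attains the Moore bound $M$ or misses it by at least $(\log M)^c$, where $c>0$ is absolute. Hence each positive defect or excess occurs for only finitely many such graphs, and for every fixed degree the excess of cages tends to infinity with the girth. For fixed diameter or girth, with a few exceptions, we obtain a gap polynomial in the degree. We also prove the conjecture of Delorme and Pineda-Villavicencio on graphs with cyclic defect or excess.

## 1. Introduction

Let $d\ge3$, $k\ge2$ and $Q=d-1$. The Moore bound applies to four classes of finite graphs:

- **(a)** maximum degree at most $d$ and diameter at most $k$;
- **(b)** minimum degree at least $d$ and girth at least $2k+1$;
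- **(c)** bipartite, maximum degree at most $d$ and diameter at most $k+1$;
- **(d)** minimum degree at least $d$ and girth at least $2k+2$.

Put $M=1+d(1+Q+\dots+Q^{k-1})$ in (a) and (b), and $M=2(1+Q+\dots+Q^k)$ in (c) and (d). The order $n$ is at most $M$ in (a) and (c), and at least $M$ in (b) and (d). The difference $|n-M|$ is called the *defect* or the *excess*, respectively.

### Previous results

Let $k\ge3$. Equality $n=M$ is impossible in (a) and (b), by Bannai and Ito [2] and Damerell [9]. In (c) and (d) it forces $k\in\{3,5\}$, by Feit and Higman [12].

Most later work excludes particular small differences. Bannai and Ito [3] excluded defect and excess 1 in (a) and (b). Biggs and Ito [6] excluded excess 2 in (d). Feria-Purón, Miller and Pineda-Villavicencio [13] excluded defect 2 in (a) for even $d$ and $k\ge4$. Filipovski and Alam [14] classified excess 2 for girth 7. Delorme and Pineda-Villavicencio [10] studied the *cyclic* case of defect or excess 2 (see Section 7). They proved finiteness for each odd degree, and conjectured that the Möbius ladder on 8 vertices is the only example.

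Bollobás [7] asked whether the least possible excess is unbounded, and Bermond and Bollobás [4] asked the same about the defect. Garbe [15] recently answered both questions by treating $k=3$ and $k=5$. In (b) he obtained excess $\Omega(d)$ and $\Omega(d^{3/5})$, respectively. In (a) he obtained defect $\Omega(d^{1/2})$ and $\Omega(d^{3/10})$.

To our knowledge, these are the only unbounded lower bounds known without a symmetry assumption such as vertex-transitivity [5]. None was known for any fixed degree or for even girth, and finiteness was open even for defect 2.

### New results

**Theorem 1.** *There are absolute constants $c>0$ and $M_0$ with the following property. If $d\ge3$, $k\ge3$ and $M\ge M_0$, then every graph in one of the classes (a)–(d) satisfies*
$$n=M\qquad\text{or}\qquad |n-M|\ge(\log M)^c .$$

Thus, over all $d\ge3$ and $k\ge3$ together, **only finitely many graphs have any prescribed positive defect or excess**. For every fixed degree, including $d=3$, the defect and the excess grow at least as a fixed power of the diameter or girth.

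**Theorem 2.** *Fix $k$, with $k=4$ or $k\ge6$ in (a) and (b), or with $k\ge6$ in (c) and (d). There is $c_k>0$ such that $|n-M|\ge d^{c_k}$ for all sufficiently large $d$.*

Together with [15], this gives a gap polynomial in $d$ for every diameter at least 3 and every odd girth at least 7.

**Theorem 3.** *The Möbius ladder on 8 vertices is the only graph with $d\ge3$, $k\ge2$ and cyclic defect or excess.*

Theorems 1 and 2 do not cover $k=2$, and we do not compute their exponents. For $k\in\{3,5\}$ in (a) and (b), Garbe's bounds are stronger than Theorem 1.

### Method

The eigenvalues of a graph near the Moore bound lie in $k$ very short clusters of unequal weights. Since discriminants and resultants are nonzero integers, much of the weight must sit on eigenvalues of very large multiplicity.

We then show that the defect matrix is locally a combination of tree isometries with polynomial coefficients. This forces the large multiplicities to be proportional to the cluster weights. Conjugate eigenvalues have equal multiplicities, so we obtain a Galois-stable set crowded into too few clusters. Its discriminant would be less than 1.

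Comparing the multiplicities of conjugates goes back to [2, 9, 12]. The discriminant argument is in the tradition of Schur and Fekete, and Garbe [15] also combines clustering with the integrality of a determinant. Lemma 11 uses Lück's determinant trick [16]. Section 4 is related in spirit to quantum ergodicity on regular graphs [1].

**Conventions.** We prove Theorems 1 and 2 by contradiction, along a sequence of graphs with $M\to\infty$. Asymptotic notation refers to this sequence, and $X\ll Y$ means $X=O(Y)$. We freely discard initial terms and pass to subsequences. We write $q=\sqrt Q$, and $\mathbf e_x$ for the indicator vector of a vertex $x$.

We use three classical facts. If $f$ has degree $j$ and $|f|\le1$ on $[-2q,2q]$, then $|f'|\le j^2/(2q)$ there (Markov) and $|\frac{d}{d\theta}f(2q\cos\theta)|\le j$ (Bernstein). A $K$-Lipschitz function on $[-\delta,\delta]$ is uniformly within $O(K\delta/j)$ of a polynomial of degree at most $j$ (Jackson).

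## 2. The defect matrix

In Sections 2–6 we consider a sequence of graphs $\Gamma$ from one of the four classes, with
$$k\ge3,\qquad M\to\infty,\qquad 1\le|n-M|\le M^{o(1)} .$$
In particular $n\asymp q^{2k}$.

Define $F_{-1}=0$, $F_0=1$ and $F_{j+1}=xF_j-QF_{j-1}$. Put $N_0=1$ and $N_j=F_j-F_{j-2}$ for $j\ge1$. If $A$ is the adjacency matrix of a $d$-regular graph, then $A_j=N_j(A)$ counts non-backtracking walks of length $j$.

Let $\varepsilon=1$ in (a) and (b), let $\varepsilon=0$ in (c) and (d), and put
$$G=F_k+\varepsilon F_{k-1}.$$
So $G$ is the sum of the $N_j$ with $j\le k$, restricted to $j\equiv k\pmod2$ when $\varepsilon=0$.

**Lemma 4.** *The graph $\Gamma$ is connected and $d$-regular, has girth greater than $4k/3$, and is bipartite if $\varepsilon=0$.*

*Proof.* A vertex of degree other than $d$ changes the Moore count by at least $Q^{k-1}>|n-M|$. This gives regularity. In (b) and (d) every component has at least $M$ vertices, which gives connectivity.

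Suppose in (a) or (c) that there is a cycle of length $g\le4k/3$. Split it into two paths with common ends, of lengths $\lfloor g/2\rfloor$ and $\lceil g/2\rceil$. They have at least $\frac12Q^{k-\lceil g/2\rceil}\ge\frac12Q^{k/6}$ common non-backtracking continuations of length $k-\lceil g/2\rceil$. Each continuation causes a repetition in the Moore count, so the defect is too large.

In (d), let $Y(u)$ be the set of vertices whose distance from $u$ is at most $k$ and congruent to $k$ modulo 2. Then $|Y(u)|=M/2$, and $Y(u)\cap Y(v)=\emptyset$ for adjacent $u,v$. Hence $|Y(u)\setminus Y(u')|\le n-M$ when $u,u'$ have a common neighbour. A cycle of length $2s+1$ therefore gives $M/2\le s(n-M)$. More than $n/2$ vertices lie within distance $k$ of any edge, so the diameter is at most $2k+2$. A shortest odd cycle would thus have $s\le2k+2$, which is impossible. ∎

If $\varepsilon=1$, let $J^*$ be the all-one matrix. If $\varepsilon=0$, let it be the $0/1$ matrix of pairs at distance congruent to $k$ modulo 2. Entrywise, $G(A)\ge J^*$ in (a) and (c), and $G(A)\le J^*$ in (b) and (d). Choose the sign so that
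$$B=\pm\bigl(G(A)-J^*\bigr)$$
is nonnegative, and put $H=\pm G$ with the same sign.

The matrix $B$ is symmetric and integral, and it commutes with $A$. Its rows have a common sum $\delta\ge1$, equal to $|n-M|$ or $|n-M|/2$. By Lemma 4,
$$B(x,y)=0\quad\text{if }\operatorname{dist}(x,y)\le k/3. \tag{1}$$

For $j\le k$ the entries of $A_j$ are at most $4\delta$. Indeed, they are at most $\delta+1$ if $N_j$ occurs in $G$, and otherwise we use $QA_j\le AA_{j+1}$.

Let $W$ be the orthogonal complement of the constant vector and, if $\varepsilon=0$, of the $\pm1$ vector of the bipartition. On $W$ we have $B=H(A)$. Let $\Lambda$ be the set of eigenvalues of $A$ on $W$, with multiplicities $m_\lambda$. It is a Galois-stable set of algebraic integers, conjugates have equal multiplicities, and
$$|H(\lambda)|\le\delta\qquad(\lambda\in\Lambda).$$

## 3. Clusters of eigenvalues

Define $a(\theta)>0$ and a continuous function $\psi$ with $\psi(0)=0$ by
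$$a\,e^{\mathrm i\psi}=e^{\mathrm i(k+1)\theta}\bigl(1+\varepsilon e^{-\mathrm i\theta}/q\bigr).$$
Since $F_j(2q\cos\theta)=q^j\sin((j+1)\theta)/\sin\theta$, we have
$$G(2q\cos\theta)\sin\theta=q^ka\sin\psi .$$
Here $\frac14<a<2$, $\psi(\pi)=(k+1)\pi$, and $\psi'=k+\operatorname{Re}(1+\varepsilon e^{-\mathrm i\theta}/q)^{-1}\in[k,k+4]$.

The roots of $G$ are therefore $\rho_i=2q\cos\theta_i$ for $1\le i\le k$, where $\psi(\theta_i)=i\pi$. They satisfy
$$\theta_i=\frac{i\pi}{k+1}+O\Bigl(\frac1{qk}\Bigr),\qquad G'(\rho_i)=(-1)^{i+1}\frac{q^{k-1}a(\theta_i)\psi'(\theta_i)}{2\sin^2\theta_i}. \tag{2}$$
Their distances from each other and from $\pm2q$ are $\gg q/k^2$.

Put $\omega=10\delta q^{1-k}$, so that $\omega/q=n^{-1/2+o(1)}$. Factoring $G$ gives
$$|G(\rho_i\pm\omega)|=(1+o(1))\,\omega\,|G'(\rho_i)|>\delta.$$
The function $|G|$ is unimodal between consecutive roots and monotone beyond the extreme roots. Hence $\Lambda$ is the disjoint union of the *clusters*
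$$\Lambda_i=\{\lambda\in\Lambda:|\lambda-\rho_i|<\omega\}\subset[-2q,2q].$$

Let $E_i$ be the spectral projection for $\Lambda_i$, and put
$$w(\theta)=\frac{2dQ\sin^2\theta}{(Q-1)^2+4Q\sin^2\theta},\qquad p_i=\frac{w(\theta_i)}{\psi'(\theta_i)} .$$

**Lemma 5.** *For all $i$ and all vertices $x,y$,*
$$E_i(x,x)=p_i+O(n^{-1/3}),\qquad |E_i(x,y)|\le\delta k^{O(1)}q^{-\operatorname{dist}(x,y)}+O(n^{-1/3}).$$

*Proof.* Let $f(u)=G(u)/((u-\rho_i)G'(\rho_i))$. On $[-2q,2q]$ we have $|G|\le2(k+1)q^k$. So (2) and Markov's inequality give $|f|\le k^{O(1)}$ and $|f'|\le k^{O(1)}/q$ there. Thus $f(A)-E_i$ has norm at most $n^{-1/2+o(1)}$ on $W$. Also $f(\pm d)=O(n^{1/2})$, and the projections onto the omitted eigenvectors have entries $\pm1/n$. It therefore suffices to prove the estimates for $f(A)$.

The $N_j$ are orthogonal for the spectral measure $\kappa$ of the $d$-regular tree. This is a probability measure on $[-2q,2q]$, and $\int N_j^2\,d\kappa=N_j(d)\ge q^{2j}$. Hence $f=\sum_{j<k}c_jN_j$ with $|c_j|\le k^{O(1)}q^{-j}$. The bound on the entries of $A_j$ now gives the second estimate.

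By the girth bound, the diagonal entries of $f(A)$ equal $c_0=\int f\,d\kappa$. The recurrence gives, by induction,
$$\int\frac{N_j(u)-N_j(\rho_i)}{u-\rho_i}\,d\kappa(u)=F_{j-1}(\rho_i)=\frac{\operatorname{Im}z^j}{q\sin\theta_i},\qquad z=qe^{\mathrm i\theta_i}.$$
Sum over the $j$ occurring in $G$. Continuing this progression through the negative integers changes the sum by $O(1)$. Therefore
$$c_0G'(\rho_i)=\frac1{q\sin\theta_i}\operatorname{Im}\frac{z^{k+1}(1+\varepsilon/z)}{z-1/z}+O(1)
=\frac{(-1)^{i+1}q^ka(\theta_i)(q+1/q)}{(q-1/q)^2+4\sin^2\theta_i}+O(1).$$
Dividing by the expression in (2) gives $c_0=p_i+O(q^{1-k})$, and $q^{1-k}\ll n^{-1/3}$ because $k\ge3$. ∎

We have $\sin^2\theta_i\ll kp_i\le2$, and in particular $p_i\gg k^{-3}$. Taking traces gives
$$\sum_{\lambda\in\Lambda_i}m_\lambda=np_i\bigl(1+O(n^{-1/4})\bigr),\qquad \sum_ip_i=1+o(1). \tag{3}$$

**Lemma 6.** *After passing to a subsequence, the following hold.*

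1. $\liminf k\sum_ip_i^2>1$.
2. *There are thresholds $\tau$ such that $k_\tau=\#\{i:kp_i>\tau\}$ satisfies $k\ll k_\tau\le\frac25(k+1)$. Moreover, for any $\xi=o(1)$, only $o(k)$ indices satisfy $|kp_i-\tau|\le\xi$.*

*Proof.* Suppose first that $k$ is constant. Then $q\to\infty$ and
$$p_i\to\frac2{k+1}\sin^2\frac{i\pi}{k+1}. \tag{4}$$
So $k\sum p_i^2\to3k/(2k+2)\ge9/8$. Take $\tau$ strictly between the two largest distinct limits of the $kp_i$. Then $k_\tau=1$ for odd $k$ and $k_\tau=2$ for even $k$.

If $k\to\infty$, then $kp_i=w(i\pi/(k+1))+o(1)$ uniformly. As a function of $\sin^2\theta$, $w$ vanishes at 0 and has derivative in $[4/27,12]$. So the numbers $kp_i$ have mean $1+o(1)$, and a positive proportion of them are below $1/2$. This proves part 1. For part 2 take $\tau=w(\pi/3)$, which gives $k_\tau\sim k/3$. ∎

The next lemma says that algebraic integers cannot crowd into the clusters.

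**Lemma 7.** *Let $(x_\lambda)$ be a probability vector on $\Lambda$ that is constant on Galois orbits. Put $X_i=\sum_{\lambda\in\Lambda_i}x_\lambda$ and $\Delta=\sum x_\lambda^2$. If $\Delta=O(1/k)$, then, uniformly,*
$$k\Bigl(\sum_iX_i^2-\Delta\Bigr)+\Delta\le1+o(1).$$

*Proof.* The discriminants and pairwise resultants of the minimal polynomials are nonzero integers. Hence
$$\sum_{\lambda\ne\lambda'}x_\lambda x_{\lambda'}\log|\lambda-\lambda'|\ge0. \tag{5}$$
Let $u=1-1/k$. For $\lambda=2q\cos\theta$ and $\lambda'=2q\cos\theta'$, put
$$\begin{aligned}U(\lambda,\lambda')&=\log\frac qu+\log|1-ue^{\mathrm i(\theta+\theta')}|+\log|1-ue^{\mathrm i(\theta-\theta')}|\\&=\log\frac qu-2\sum_{j\ge1}\frac{u^j}j\cos j\theta\cos j\theta' .\end{aligned}$$
The first expression gives $U\ge\log(q/k^2)$. It also gives $U\ge\log|\lambda-\lambda'|$, because $|1-ue^{\mathrm i\phi}|^2\ge u|1-e^{\mathrm i\phi}|^2$. The second expression gives $\sum_{\lambda,\lambda'}x_\lambda x_{\lambda'}U\le\log(q/u)$.

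Subtract (5), and discard the nonnegative terms from pairs in different clusters:
$$\Bigl(\sum_iX_i^2-\Delta\Bigr)\log\frac q{2\omega k^2}+\Delta\log\frac q{k^2}\le\log\frac qu .$$
Now divide by $\log q$, using $\log(q/(2\omega k^2))\sim k\log q$ and $(\log k)/k=o(\log q)$. ∎

## 4. A polynomial model for the defect matrix

In Sections 4 and 5 we assume that Theorem 1 is false. Then there is a sequence as above with
$$\delta=L^{o(1)},\qquad\text{where }L=\log n .$$
Put $s_0=\lfloor L^{1/10}\rfloor$.

**Proposition 8.** *There are an integer $0\le r\le kL^{-1/3}$ and a symmetric $n\times n$ matrix $C(t)$ over $\mathbb Z[t]$ with the following properties.*

1. *Its entries have degree at most $r$. For $|t|\le2q$, its absolute row sums are at most $\delta$.*
2. *Its diagonal is zero, each row has at most $\delta$ nonzero entries, and at least $n/2$ rows are nonzero.*
3. *For all $i$ and $0\le s\le s_0$,*
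$$\bigl|\operatorname{tr}(E_iB^s)-p_i\operatorname{tr}C(\rho_i)^s\bigr|\le n\exp(-L^{1/6}).$$

If $k\le L^{1/2}$, then $\log q\gg L^{1/2}$. In this case $C(t)=B$ and $r=0$ work, by (1) and Lemma 5.

For the rest of this section assume $k>L^{1/2}$, and put
$$r=\lfloor2\log_2\delta\rfloor,\qquad \ell=\lfloor L^{1/5}\rfloor .$$
Then $s_0(r+1)=o(\ell)$ and $s_0\ell=o(k)$. Write $D(x,j)$ for the ball of radius $j$ about $x$. Balls of radius $O(\ell)$ are isometrically embedded trees.

### 4.1 A conservation law

Given an edge $x_0x_1$, let the vector $u_h$ count, by endpoint, the non-backtracking walks of length $h$ from $x_0$ whose first step is not to $x_1$. Put $u_{-1}=\mathbf e_{x_1}/Q$. Then $Au_h=u_{h+1}+Qu_{h-1}$ for $h\ge0$. Define $v_h$ in the same way from an edge $y_0y_1$.

If $X$ commutes with $A$, then $\langle Au_h,Xv_h\rangle=\langle u_h,XAv_h\rangle$. Induction on $h$ gives
$$\langle u_{h+1},Xv_h\rangle-\langle u_h,Xv_{h+1}\rangle=Q^h\bigl(X(x_0,y_1)-X(x_1,y_0)\bigr). \tag{6}$$

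A path $z_0\dots z_{j+1}$ defines a *slide* between the directed paths $z_0\dots z_j$ and $z_1\dots z_{j+1}$. All paths of length $j=O(\ell)$ that start or end at $x$ are connected by slides within $D(x,j)$. Indeed, since $d\ge3$, two paths starting at $x$ can both be slid back to a path entering $x$ by an edge that neither uses.

Call $x$ *plain* if, for every $1\le s\le s_0$,
$$B^s(x,y)=0\quad\text{whenever}\quad s\log_2\delta<\operatorname{dist}(x,y)\le100\ell .$$

**Lemma 9.** *All but at most $nQ^{-k/10}$ vertices are plain.*

*Proof.* Fix $X=B^s$ and $j\le100\ell$, and let $h=\lfloor k/8\rfloor$. For a path $z_0\dots z_{j+1}$, apply (6) with $(x_0,x_1,y_1,y_0)=(z_0,z_1,z_j,z_{j+1})$. Each inner product sums $X$ over the endpoint pairs of certain extensions of this path. These extensions have length $j+2h+2<k/2$, so they are determined by their endpoints. Since $X\ge0$ has total sum $n\delta^s$,
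$$\sum_{z_0\dots z_{j+1}}|X(z_0,z_j)-X(z_1,z_{j+1})|\le2n\delta^sQ^{-h}.$$
The summands are integers, so the right side bounds the number of slides that change the value of $X$.

Discard all vertices within distance $100\ell$ of such a slide, for all $s$ and $j$. This removes at most $nQ^{-h+O(\ell)}$ vertices. For a remaining vertex $x$, the function $X(x,\cdot)$ is constant on each sphere of radius $j\le100\ell$ about $x$. That sphere has at least $2^j$ points and the row sum is $\delta^s$. So the constant is zero if $2^j>\delta^s$. ∎

Let $S(x)=\{y:B(x,y)>0\}$. Let $V_0$ be the set of plain vertices, and put
$$V_{j+1}=\{x:D(x,100\ell)\cup S(x)\subseteq V_j\},\qquad V_*=V_{2s_0+5}.$$
Each step multiplies the size of the complement by at most $Q^{O(\ell)}$. So at most $nQ^{-k/20}$ vertices lie outside $V_*$.

### 4.2 Blocks

Let $x\in V_1$. Any $y,y'\in S(x)$ satisfy $B^2(y,y')>0$, so
$$\operatorname{dist}(y,y')\le r\quad\text{or}\quad\operatorname{dist}(y,y')>100\ell. \tag{7}$$
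Being at even distance at most $r$ is therefore an equivalence relation on $S(x)$. We call its classes *blocks*.

A block $K$ lies in a tree and has even diameter $2\sigma\le r$. We call $\sigma$ its *radius*, and the midpoint $c$ of a diametral path its *centre*. For $y$ within distance $O(\ell)$ of $K$,
$$\max_{z\in K}\operatorname{dist}(y,z)=\operatorname{dist}(y,c)+\sigma .$$

**Lemma 10.** *Let $x_0\in V_3$, and let $K$ be a block of $S(x_0)$ with centre $y_0$.*

1. *There is an isometry $\pi$ of $D(x_0,\ell)$ onto $D(y_0,\ell)$ such that $\pi x_0=y_0$ and each $\pi x$ is the centre of a block of $S(x)$.*
2. *There is a nonnegative integer combination $f_K$ of $N_0,\dots,N_r$ such that the part of $B\mathbf e_{x_0}$ supported on $K$ is $f_K(A)\mathbf e_{y_0}$.*
3. *The set $S(y_0)$ has a block with centre $x_0$, and the part of $B\mathbf e_{y_0}$ supported on it is $f_K(A)\mathbf e_{x_0}$.*

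*Proof.* Comparing entries of $BA_j=A_jB$ shows that, for $j\le100\ell$,
$$S(x)\text{ has a point at distance }j\text{ from }y\iff S(y)\text{ has a point at distance }j\text{ from }x. \tag{8}$$
Fix $z_*\in K$. The balls $T=D(x_0,10\ell)$ and $T'=D(z_*,10\ell)$ lie in $V_1$.

Let $x\in T$. Since $x_0\in S(z_*)$, (8) gives a point of $S(x)$ at distance $\operatorname{dist}(x,x_0)$ from $z_*$. Let $K(x)$ be its block, with centre $\pi x$ and radius $\sigma(x)$. By (7), for every $y\in T'$, the block $K(x)$ consists of exactly those points of $S(x)$ whose distance from $y$ is at most $50\ell$ and has the parity of $\operatorname{dist}(x,x_0)+\operatorname{dist}(y,z_*)$. Note that $K(x_0)=K$ and $\operatorname{dist}(\pi x,z_*)\le\operatorname{dist}(x,x_0)+r$.

Define $K'(y)\subseteq S(y)$, $\pi'y$ and $\sigma'(y)$ symmetrically for $y\in T'$. Taking the largest $j\le50\ell$ of the stated parity for which the two sides of (8) hold, we obtain
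$$\operatorname{dist}(y,\pi x)+\sigma(x)=\operatorname{dist}(x,\pi'y)+\sigma'(y)\qquad(x\in T,\ y\in T'). \tag{9}$$

Let $x,x'\in D(x_0,5\ell)$ be adjacent. Replacing $x$ by $x'$ changes the right side of (9) by $\pm1$. Taking $y=\pi x$ and $y=\pi x'$ leaves two possibilities:

- $\pi x$ and $\pi x'$ are adjacent, and $\sigma(x')=\sigma(x)$;
- $\pi x=\pi x'$, and $\sigma(x')=\sigma(x)\pm1$.

Suppose the second holds, say with $\sigma(x')=\sigma(x)+1$. Then (9) shows that every $\pi'y$ is closer to $x$ than to $x'$. Go from $x$ through $x'$ to a vertex $x''$ at distance $r+1$ from $x$. At $x''$ the right side of (9) exceeds $r$ for every $y\in T'$. But for $y=\pi x''$ the left side is $\sigma(x'')\le r$, a contradiction.

So $\sigma$ is constant on $D(x_0,5\ell)$, and likewise $\sigma'$ is constant on $D(z_*,5\ell)$. For $x\in D(x_0,4\ell)$, putting $y=\pi x$ in (9) gives $\sigma=\operatorname{dist}(x,\pi'\pi x)+\sigma'$. By symmetry $\sigma=\sigma'$, and hence $\pi'\pi x=x$. Now (9) shows that $\pi$ is an isometry on $D(x_0,4\ell)$. It is onto $D(y_0,4\ell)$ by counting. This proves part 1.

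By (7), $B(x,\pi\tilde x)=0$ for $x,\tilde x\in D(x_0,4\ell)$ with $\operatorname{dist}(x,\tilde x)>2r$. Given a path $z_0\dots z_{j+1}$ in $D(x_0,\ell)$, apply (6) with $X=B$ and $h=r$ to the edges $z_0z_1$ and $(\pi z_{j+1})(\pi z_j)$. Both inner products vanish, so
$$B(z_0,\pi z_j)=B(z_1,\pi z_{j+1}).$$
By sliding, there are integers $b_j\ge0$ with $B(x_0,\pi x)=B(x,y_0)=b_{\operatorname{dist}(x,x_0)}$ for all $x\in D(x_0,r)$.

The block $K$ consists of the points of $S(x_0)$ whose distance from $y_0$ lies in $\{\sigma,\sigma-2,\dots\}$. The block $K'(y_0)$, whose centre is $x_0$, has the analogous description. So parts 2 and 3 hold with $f_K=b_\sigma N_\sigma+b_{\sigma-2}N_{\sigma-2}+\cdots$. ∎

### 4.3 Proof of Proposition 8

For $x,y\in V_3$, let $C_{xy}$ be the sum of the $f_K$ over the blocks $K$ of $S(x)$ with centre $y$. Let all other entries be zero.

Distinct blocks with the same centre have distinct polynomials, so Lemma 10(3) shows that $C$ is symmetric. Property 1 follows from $|N_j(t)|\le N_j(d)$ on $[-2q,2q]$ and $\sum_Kf_K(d)=\delta$. The diagonal vanishes by (1). For $x\in V_5$ we have $B\mathbf e_x=\sum_yC_{xy}(A)\mathbf e_y$, so row $x$ is nonzero. This proves property 2.

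Fix $s\le s_0$ and write $P=C^s$. If $x\in V_j$, then the centres of its blocks lie in $V_{j-2}$. Since $AB=BA$, induction gives
$$B^s\mathbf e_x=\sum_yP_{xy}(A)\mathbf e_y\qquad(x\in V_*). \tag{10}$$

We claim that *if $x\in V_*$, $y\ne x$ and $P_{xy}\ne0$, then $\operatorname{dist}(x,y)>\ell$.*

There is a chain of successive block centres leading from $x$ to $y$ in $s$ steps. Composing the isometries of Lemma 10 gives an isometry $\Pi:D(x,\ell)\to D(y,\ell)$. Each $x'\in D(x,\ell)$ is joined to $\Pi x'$ by such a chain inside $V_3$. Hence, entrywise,
$$B^s\mathbf e_{x'}\ge f_1(A)\cdots f_s(A)\,\mathbf e_{\Pi x'}$$
for some block polynomials $f_1,\dots,f_s$. So $B^s(x',z)>0$ for some $z$ within distance $sr$ of $\Pi x'$.

Suppose that $0<\operatorname{dist}(x,y)\le\ell$. Since $d\ge3$, some edge at $x$ does not point towards $y$ and has an image under $\Pi$ that does not point towards $x$. Take $x'$ at distance $\ell$ from $x$ through this edge. Then $\operatorname{dist}(x',\Pi x')=2\ell+\operatorname{dist}(x,y)$, so $\ell<\operatorname{dist}(x',z)<4\ell$. This contradicts the plainness of $x'$ and proves the claim.

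Each row of $P$ has at most $\delta^s$ nonzero entries, each bounded by $\delta^s$ on $[-2q,2q]$. By Markov's inequality, $E_iP_{xy}(A)$ differs from $P_{xy}(\rho_i)E_i$ by $O(\delta^sn^{-1/3})$ in norm. So (10), the claim and Lemma 5 give, for $x\in V_*$,
$$(E_iB^s)(x,x)=p_iP_{xx}(\rho_i)+O\Bigl(\delta^{2s+1}\bigl(k^{O(1)}q^{-\ell}+n^{-1/3}\bigr)\Bigr).$$
For $x\notin V_*$, both $(E_iB^s)(x,x)$ and $p_iP_{xx}(\rho_i)$ are $O(\delta^s)$. Since $\delta^{s_0}\le\exp(L^{1/10+o(1)})$, summing over $x$ proves property 3. ∎

## 5. Proof of Theorem 1

Let $\theta$ be uniformly distributed in $(0,\pi)$, and put $t=2q\cos\theta$ and $i=\lceil k\theta/\pi\rceil$. "Most $\theta$" means all $\theta$ outside a set of measure $o(1)$. "Most $i$" means all but $o(k)$ indices. If a statement holds for most $\theta$, then for most $i$ it holds for some $\theta$ belonging to $i$. Error terms are uniform outside the exceptional sets.

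### 5.1 Comparing the two spectra

The angles of $\rho_i$ and of all points of $\Lambda_i$ are within $O(1/k)$ of $\theta$. So if $f$ has degree $O(r)$ and is bounded by $L^{o(1)}$ on $[-2q,2q]$, Bernstein's inequality gives
$$|f(t)-f(\lambda)|\le L^{-1/4}\qquad(\lambda\in\Lambda_i\cup\{\rho_i\}). \tag{11}$$

Let $\alpha_\theta$ be the measure with mass $m_\lambda/p_i$ at $H(\lambda)$ for each $\lambda\in\Lambda_i$. Let $\beta_\theta$ count the eigenvalues of $C(t)$ with multiplicity. Both measures are supported on $[-\delta,\delta]$.

Put $\eta=L^{-1/20}$. The *bump* at $y$ is the function equal to 1 within distance $\eta$ of $y$, equal to 0 beyond distance $2\eta$, and linear in between. For every $\theta$, if $g$ is a bump or the constant 1, then
$$\int g\,d\alpha_\theta=\int g\,d\beta_\theta+O(nL^{-1/30}). \tag{12}$$

To see this, use Jackson's theorem to approximate $g$ within $O(\delta/(\eta s_0))$ by a polynomial of degree at most $s_0$. This polynomial is bounded on $[-1,1]$, so its coefficients are $e^{O(s_0)}$. Proposition 8(3) and $p_i\gg k^{-3}$ then give (12) with $C(\rho_i)$ in place of $C(t)$. Finally, $\|C(t)-C(\rho_i)\|\le\delta L^{-1/4}$ by (11), and the ordered eigenvalues differ by at most this amount.

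### 5.2 The spectral curve

Factor
$$\det(yI-C(t))=\prod_PP(t,y)^{\nu_P}$$
into distinct irreducible polynomials $P\in\mathbb Z[t,y]$, monic in $y$. We call these the *factors*. Their roots in $y$ are $O(|t|^r)$ as $t\to\infty$. So in a product of factors of degree $b$ in $y$, the coefficient of $y^{b-j}$ has degree at most $jr$ in $t$. Such a product is bounded by $(2\delta)^b$ on $[-2q,2q]\times[-\delta,\delta]$.

One linear factor may account for nearly the whole determinant, and we set it aside. After passing to a subsequence, one of the following holds.

- Some factor $y-\varphi(t)$ has exponent $\gg n$. Call it $P_0$, and put $m=n-\nu_{P_0}$.
- The factors linear in $y$ have exponents $o(n)$, uniformly. Put $P_0=1$ and $m=n$.

In the first case, $m$ is the rank of $C(t)-\varphi(t)I$ for generic real $t$. This matrix has at least $n/2$ nonzero rows and at most $\delta+1$ nonzero entries in each column. The columns of a column basis must between them meet every nonzero row. So in both cases $m\ge n/(2\delta+2)$, and **the error in (12) is $o(m)$**.

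**Lemma 11.** *Fix $\gamma>0$.*

1. *Let $P,P'$ be factors, possibly equal. Choose $\theta$ at random, and then a uniformly random pair of distinct roots $y$ of $P(t,\cdot)$ and $y'$ of $P'(t,\cdot)$, if such pairs exist. Then $|y-y'|\le L^{-\gamma}$ with probability $o(1)$, uniformly in $P,P'$.*
2. *Let $R$ be a product of factors, of bounded degree in $y$. Among the $\lambda\in\Lambda$ with $R(\lambda,H(\lambda))\ne0$, counted with multiplicity, a proportion $o(1)$ satisfy $|R(\lambda,H(\lambda))|\le L^{-\gamma}$.*

*Proof.* If a random variable satisfies $|Y|\le L^{o(1)}$ and $\mathbb E\log|Y|\ge0$, then $\Pr(|Y|\le L^{-\gamma})=o(1)$. The upper bound holds in both parts, so it remains to check the expectation.

In part 1, the product of the differences $y-y'$ is, up to sign, a resultant or a discriminant. It is a nonzero polynomial $f\in\mathbb Z[t]$. Jensen's formula applied to $f(q(z+1/z))$ gives $\mathbb E\log|f(2q\cos\theta)|\ge0$.

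In part 2, the product of the nonzero values, with multiplicity, is a nonzero rational integer. ∎

The next lemma turns exponents of factors into multiplicities of eigenvalues.

**Lemma 12.** *Let $R$ be a product of distinct factors, divisible by $P_0$, of bounded degree $b$ in $y$. Suppose that $\nu_P\gg m$ for each factor $P$ of $R$. (We allow $R=1$ if $P_0=1$.) Put*
$$Z=\{\lambda\in\Lambda:R(\lambda,H(\lambda))=0\},\qquad m'=\sum_{\lambda\in\Lambda\setminus Z}m_\lambda .$$
*Let $h_i$ be the total multiplicity of the $\lambda\in\Lambda_i\setminus Z$ with $|R(\lambda,H(\lambda))|\le L^{-1/30}$.*

1. *We have $|Z|\le bk$ and $m'\le(1+o(1))m$. For most $i$, $h_i=o(p_im)$.*
2. *For most $i$, the set $Z\cap\Lambda_i$ has exactly $b$ elements. Each satisfies $P(\lambda,H(\lambda))=0$ for exactly one factor $P$ of $R$, and*
$$m_\lambda=p_i(\nu_P+o(m)).$$

*Proof.* The case $R=1$ is trivial, so let $b\ge1$. Since $r<k$, the polynomial $R(x,H(x))$ has degree $bk$. Hence $|Z|\le bk$.

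Lemma 11(2) gives $\sum_ih_i=o(m')$. By (11), for every $\theta$:

> (∗) Any $\lambda\in\Lambda_i\setminus Z$ for which $H(\lambda)$ is within $2\eta$ of a root of $R(t,\cdot)$ is counted in $h_i$.

The bound on $m'$ is trivial if $P_0=1$. Otherwise it suffices to prove it for $R=P_0$, since enlarging $R$ can only decrease $m'$. Let $g$ be the bump at $\varphi(t)$. For every $\theta$ we have $\int(1-g)\,d\beta_\theta\le m$. By (12) and (∗), the set $\Lambda_i\setminus Z$ has total multiplicity at most $p_i(m+o(m))+h_i$. Summing over $i$ gives $m'\le(1+o(1))m+o(m')$, as required.

It follows that $\sum h_i=o(m)$. Since $kp_i\gg\sin^2\theta_i$, we get $h_i=o(p_im)$ for most $i$. This proves part 1.

Let $y_1,\dots,y_b$ be the roots of $R(t,\cdot)$. Let $\nu_j$ be the exponent of the factor to which $y_j$ belongs, and let $g_j$ be the bump at $y_j$. The remaining eigenvalues of $C(t)$ have total multiplicity at most $m$. By Lemma 11(1), for most $\theta$ the $y_j$ are pairwise more than $L^{-1/(100b)}$ apart and $\int g_j\,d\beta_\theta=\nu_j+o(m)$. For these $\theta$, (12) gives
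$$\sum_{\lambda\in\Lambda_i}m_\lambda\,g_j(H(\lambda))=p_i(\nu_j+o(m)). \tag{13}$$

Suppose that $\lambda\in\Lambda_i$ and $P(\lambda,H(\lambda))=0$ for a factor $P$ of $R$. Then $|P(t,H(\lambda))|\le L^{-1/4}$ by (11). The separation of the roots now shows that $H(\lambda)$ is within $\eta$ of a root $y_j$ of $P(t,\cdot)$, and more than $2\eta$ from all other roots of $R(t,\cdot)$. In particular $P$ is unique. We say that $\lambda$ is *attached* to $y_j$.

By (∗) and (13), for most $i$ the eigenvalues attached to $y_j$ have total multiplicity $p_i(\nu_j+o(m))>0$. So in most clusters each of the $b$ roots has at least one eigenvalue attached. Since $|Z|\le bk$, in most clusters each has exactly one. ∎

### 5.3 The contradiction

Let $\nu$ be the largest exponent of a factor other than $P_0$. After passing to a subsequence, either $\nu=o(m)$ or $\nu\gg m$.

**Case 1: $\nu=o(m)$.** Apply Lemma 12 with $R=P_0$. Together with (3), it shows that for most $i$
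$$\sum_{\lambda\in\Lambda_i\setminus Z}m_\lambda=(1+o(1))\,p_im. \tag{14}$$

Let $\beta'_\theta$ be the part of $\beta_\theta$ coming from the factors other than $P_0$. It has mass $m$. Under $\beta'_\theta\otimes\beta'_\theta$, for generic $\theta$, equal pairs have mass at most $\nu m=o(m^2)$. By Lemma 11(1), distinct pairs at distance at most $4\eta$ have expected mass $o(m^2)$. So for most $\theta$, every interval of length $4\eta$ has $\beta'_\theta$-mass $o(m)$.

Take such a $\theta$, and let $\lambda\in\Lambda_i\setminus Z$. If $H(\lambda)$ is within $2\eta$ of a root of $P_0(t,\cdot)$, then $m_\lambda\le h_i$. Otherwise (12), applied to the bump at $H(\lambda)$, gives $m_\lambda=o(p_im)$. Thus there is $\xi=o(1)$ such that, for most $i$, the set
$$\Sigma=\{\lambda\in\Lambda\setminus Z:m_\lambda\le\xi m/k\}$$
contains all of $\Lambda_i\setminus Z$.

The set $\Sigma$ is Galois-stable. By (14) and the bound on $m'$, its total multiplicity is $(1+o(1))m$. Apply Lemma 7 with $x_\lambda$ proportional to $m_\lambda$ on $\Sigma$ and zero elsewhere. Then $\Delta=o(1/k)$, and $X_i=(1+o(1))p_i$ for most $i$. Since $p_i\le2/k$, we obtain
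$$k\sum_ip_i^2\le1+o(1).$$
This contradicts Lemma 6(1).

**Case 2: $\nu\gg m$.** Let $P_1\ne P_0$ have exponent $\nu$. Its degree in $y$ is at most $m/\nu=O(1)$. Apply Lemma 12 with $R=P_0P_1$. By the choice of $P_0$, we have $b\ge2$.

For $\lambda\in Z$, put $\nu(\lambda)=\nu_{P_1}$ if $P_1(\lambda,H(\lambda))=0$, and $\nu(\lambda)=\nu_{P_0}$ otherwise. With $\tau$ from Lemma 6, the set
$$\Sigma=\{\lambda\in Z:k\,m_\lambda/\nu(\lambda)>\tau\}$$
is Galois-stable.

For most $i$, all $b$ points of $Z\cap\Lambda_i$ satisfy $km_\lambda/\nu(\lambda)=kp_i+o(1)$. The other clusters together contain only $o(k)$ points of $Z$, because $|Z|\le bk$. By Lemma 6(2), we therefore have $|\Sigma|\sim bk_\tau$, and $(1+o(1))k_\tau$ clusters contain exactly $b$ points of $\Sigma$.

Lemma 7, applied to the uniform distribution on $\Sigma$, gives
$$\frac{k(b-1)+1}{b\,k_\tau}\le1+o(1).$$
Since $b\ge2$, this implies $k_\tau\ge(1-o(1))(k+1)/2$. This contradicts $k_\tau\le\frac25(k+1)$ and proves Theorem 1. ∎

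## 6. Proof of Theorem 2

For the values of $k$ in question, $n\ne M$ by [2, 9, 12]. If the theorem fails, there is a sequence as in Section 2 with $k$ fixed and $d\to\infty$. Let $p\in\mathbb R^k$ be the vector of limits in (4), and let $\mathbf 1=(1,\dots,1)$.

For a Galois orbit $O\subseteq\Lambda$, put $v(O)=(|O\cap\Lambda_i|)_{i\le k}$. Lemma 7 for the uniform distribution on $O$ gives, uniformly in $O$,
$$\Bigl\|\frac{v(O)}{|O|}-\frac{\mathbf 1}k\Bigr\|^2\le\frac1{|O|}+o(1). \tag{15}$$
By a diagonal argument, we may assume that each vector in $\mathbb Z^k$ either eventually always occurs as some $v(O)$, or eventually never does. Let $\mathcal L$ be the lattice generated by $\mathbf 1$ and the vectors of the first kind.

By (3), $p$ is a limit of convex combinations of the vectors $v(O)/|O|$. For fixed $N$, those with $|O|\le N$ eventually lie in $\mathbb R\mathcal L$. By (15), the others are within $N^{-1/2}+o(1)$ of $\mathbb R\mathcal L$. Hence $p\in\mathbb R\mathcal L$.

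Call $v$ *symmetric* if $v_i=v_{k+1-i}$ for all $i$. We claim that $\langle v,p\rangle\in\mathbb Q$ for every symmetric $v\in\mathcal L$.

Suppose that $\varepsilon=1$. The sum of each orbit is an integer, and so is $\sum\rho_i$. Hence $\sum v_i\rho_i$ is within $O(\omega)=o(1)$ of an integer. From $\psi(\theta)=(k+1)\theta-q^{-1}\sin\theta+O(q^{-2})$ we get
$$\rho_i=2q\cos\frac{i\pi}{k+1}-\frac2{k+1}\sin^2\frac{i\pi}{k+1}+o(1).$$
The cosine terms cancel in $\sum v_i\rho_i$ by symmetry. So $\langle v,p\rangle\in\mathbb Z$.

Suppose that $\varepsilon=0$. Then $\rho_i=2q\cos\frac{i\pi}{k+1}$, and hence $\sum v_i\rho_i^2=Q\zeta$, where
$$\zeta=4\langle v,\mathbf 1\rangle-2(k+1)\langle v,p\rangle$$
is a fixed algebraic number. Sums of squares over orbits are integers, and so is $\sum\rho_i^2$. Thus $Q\zeta$ is within $O(q\omega)\le Q^{-2+o(1)}$ of an integer, as $k\ge6$. By Roth's theorem [17], if $\zeta$ were irrational, then $Q\zeta$ would be within $Q^{-3/2}$ of an integer for only finitely many $Q$. So $\zeta$ is rational, and the claim follows.

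The symmetric vectors of $\mathbb R\mathcal L$ form a rational subspace containing $p$. This subspace has a basis in $\mathcal L$, and $p$ has rational inner products with that basis. Hence $p$ is rational, and so is $\cos\frac{2\pi}{k+1}$. For $k\ge3$ this forces $k\in\{3,5\}$, a contradiction. ∎

## 7. Proof of Theorem 3

Take $G=F_k+F_{k-1}$. Following [10], a $d$-regular graph has *cyclic defect* if $G(A)=J+B$, and *cyclic excess* if $G(A)=J-B$. Here $J$ is the all-one matrix and $B$ is the adjacency matrix of a cycle through all $n$ vertices.

Fajtlowicz [11] proved that for $k=2$ the Möbius ladder on 8 vertices is the only graph with cyclic defect. In all remaining cases the graph has no 4-cycle. For excess this follows from the girth. For defect with $k\ge3$, a vertex of a 4-cycle would reach each of the other three vertices twice, giving defect at least 3.

Label the vertices by $\mathbb Z_n$ along the cycle of $B$, and regard $A$ as a periodic function on $\mathbb Z^2$. The relation $AB=BA$ reads
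$$A(x+1,y)+A(x-1,y)=A(x,y+1)+A(x,y-1).$$
So on each parity class of $x+y$ we have $A(x,y)=f(x-y)+g(x+y)$, where the two arguments range independently over the integers of that parity. Since $A$ takes only two values, $f$ or $g$ is constant on each class.

It follows that there are sets $U=-U$ and $U'$ in $\mathbb Z_n$ such that
$$x\sim y\iff x-y\in U\ \text{ or }\ x+y\in U' .$$
If $n$ is odd, one parity class covers all pairs of residues, so we may take one of the two sets to be empty. If both are nonempty, then $n$ is even and they lie in opposite parity classes.

If $u\in U$ and $u'\in U'$, then $0,\,u,\,u'-u,\,u'$ is a 4-cycle. If $U'=\emptyset$, then $d\ge3$ gives $u,u'\in U$ with $u'\ne\pm u$, and $0,\,u,\,u+u',\,u'$ is a 4-cycle. Hence $U=\emptyset$.

The entries of odd powers of $A$ therefore depend only on $x+y$, and those of even powers only on $x-y$. Let $Y$ be the odd part of the polynomial $G$, evaluated at $A$. Its entries depend only on $x+y$. Since $G(A)=J\pm B$, they also depend only on $x-y$. Thus
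$$Y(x,y)=Y(x+1,y+1)=Y(x,y+2),$$
and the row sum of $Y$ is an integer multiple of $n/2$.

This row sum is $F_{k-1}(d)$ or $F_k(d)$, where $F_j(d)=1+Q+\dots+Q^j$. But $n=F_k(d)+F_{k-1}(d)\pm2$, so
$$0<F_{k-1}(d)<n/2<F_k(d)<n .$$
This contradiction proves Theorem 3. ∎
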